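\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Complete delocalization for random Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be an $N\times N$ real symmetric or Hermitian Toeplitz matrix whose diagonals are independent Gaussian variables or, more generally, independent subgaussian variables with a Gaussian component. We prove that for every $\e>0$, with overwhelming probability, every unit eigenvector of $T$ has $\ell^\infty$-norm at most $N^{-1/2+\e}$. The exponent $1/2$ is optimal, and no part of the spectrum is excluded. The result follows from an upper bound on the imaginary part of the Green function that holds at all energies down to the spectral scale $1/N$.
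\end{abstract}

\section{Introduction}

A unit vector in $\C^N$ always has a coordinate of size at least $N^{-1/2}$. It is called {\it completely delocalized} if none of its coordinates exceeds $N^{-1/2+\e}$. Erd\H os, Schlein and Yau \cite{ESY} established this property for the bulk eigenvectors of Wigner matrices. They controlled the Green function on a scale close to the eigenvalue spacing, which they reached by lowering the scale step by step. For Wigner matrices the largest coordinate is now understood very precisely \cite{BL,O}. This theory relies on the independence between one row of the matrix and the corresponding minor.

A random Toeplitz matrix has no such independence, since its first row determines all the others. The ensemble was proposed by Bai \cite{Ba}. Its limiting eigenvalue distribution was found in \cite{BDJ,HM} and has unbounded support. Sen and Vir\'ag proved that this distribution has a bounded density \cite{SV1}, and they found the asymptotics of the top eigenvalue \cite{SV2}. Much less is known about the eigenvectors. It was conjectured in \cite{SV2} that they are localized in the Fourier basis, while the numerical work of Bogomolny and Giraud \cite{Bo,BG} indicates that they are multifractal in that basis. In the standard basis, we know of no published bound on their $\ell^\infty$-norms that tends to zero.

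Here we prove that all eigenvectors are completely delocalized in the standard basis. The bound is simultaneous in the eigenvector and the coordinate. In particular it covers the extreme eigenvalues and the coordinates near $1$ and $N$.

\bigskip

We consider the matrix
\begin{equation}\label{model}
 T_{jk}=N^{-1/2}a_{j-k}\quad(1\le j,k\le N),\qquad a_{-k}=\overline{a_k},\qquad a_k=\xi_k+\tau\gamma_k\quad(1\le k<N).
\end{equation}
The real variable $a_0$ only shifts the spectrum and may be arbitrary. We impose the following conditions.
\begin{itemize}
\item[{\bf C1)}] The $\xi_k$ are independent and centered, and $\E\exp(|\xi_k|^2/C_0)\le2$ for a constant $C_0$.
\item[{\bf C2)}] The number $\tau>0$ is fixed. The $\gamma_k$ are independent standard Gaussian variables, independent of the $\xi_k$. In the {\it real case} all variables are real. In the {\it Hermitian case} the $\gamma_k$ are standard complex Gaussians.
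\end{itemize}
The choice $\xi_k=0$ gives the Gaussian Toeplitz ensembles.

\bigskip

{\it Notation.} We write $\|\cdot\|$ for the Euclidean and operator norms, $\|v\|_I^2=\sum_{f\in I}|v_f|^2$, and $x^Ty=\sum_fx_fy_f$. Sequences, such as the indicator $\one_I$, also act as diagonal matrices. Positive constants $C,c$ may depend on $C_0$, $\tau$ and on fixed exponents, and $x\asymp y$ means $cy\le x\le Cy$. Throughout, $N$ is large. A family of events holds {\it with overwhelming probability} (w.o.p.) if for each $D$ and all $N\ge N_0(D)$ every member has probability at least $1-N^{-D}$.

\bigskip

Let $G(z)=(T-z)^{-1}$. For $u\in\C^N$ put
$$
 \widehat u(\theta)=\sum_{j=1}^Nu_j\,e^{i(j-(N+1)/2)\theta}.
$$
Our results are the following.

\begin{theorem}\label{thm:green}
Let $T$ be given by \eqref{model} and assume C1) and C2). Let $q\in\C^N$ be deterministic with $\sup_\theta|\widehat q(\theta)|\le1$, for instance a coordinate vector. Then for any $\e,D>0$ and $N\ge N_0(\e,D,\tau,C_0)$,
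$$
 \P\Big\{\sup_{E\in\R}\ \sup_{\eta\ge1/N}\ \im\, q^*G(E+i\eta)q\ >N^{\e}\Big\}\le N^{-D}.
$$
\end{theorem}

\begin{theorem}\label{thm:deloc}
Under the same conditions, for any $\e,D>0$ and $N\ge N_0(\e,D,\tau,C_0)$,
$$
 \P\Big\{T\text{ has an eigenvector $u$ with $\|u\|=1$ and }\|u\|_\infty>N^{-1/2+\e}\Big\}\le N^{-D}.
$$
\end{theorem}

The proof uses the Gaussian component in an essential way, so it does not cover pure random signs. It also does not replace $N^\e$ by a power of $\log N$.

\bigskip

We outline the argument. As in \cite{SV1,SV2}, the Fourier transform turns $T$ into $PVP$, where $V$ is diagonal with independent entries and $P$ is a projection. A coordinate of $u$ becomes $N^{-1/2}$ times a sum $\sum_f\psi_fv_f$ with bounded deterministic coefficients. We bound such sums by induction on the length of the interval of frequencies $f$. As in the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}, a few bad subintervals are tolerated at each step.

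The difficulty is that the kernel of $P$ decays only like $|f-g|^{-1}$. The influence of the exterior on an interval therefore does not become small as the interval grows. However, this influence is carried by a single $\C^2$-valued sequence $s_f$. This is a form of the Christoffel--Darboux formula, or of the low displacement rank of Toeplitz matrices \cite{KKM}, whose relevance to the random model was stressed in \cite{BG}. If $s_f$ spans $\C^2$ in a quantitative sense on most subintervals, then the exterior field is controlled by the $\ell^2$-mass that it creates inside. Our main new estimate, Lemma \ref{lm:span}, gives this spanning property. It comes from combining the Pl\"ucker relation in $\C^2$ with a weak-$L^1$ bound of the kind used in \cite{AM}, applied to logarithmic derivatives of the Green function.

This argument requires a density of states that is not too small. At energies of order $\sqrt{\log N}$ we use instead that only a sparse set of frequencies can resonate, and we count resonances scale by scale, in the spirit of Levitov \cite{L}.

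\section{Proof of Theorem \ref{thm:green}}

By the Poisson formula it suffices to take $\eta=1/N$. By the spectral theorem,
\begin{equation}\label{var}
 \im\,q^*G(E+i/N)q=\sup_{u\ne0}\frac{N|q^*u|^2}{\|u\|^2+N^2\|(T-E)u\|^2}.
\end{equation}
The assertion is unaffected by shifting $T$ or multiplying it by a fixed constant. We may thus assume that $2\tau^2=1$ and that $a_0$ is an independent centered Gaussian, of variance $1$ in the real case and $1/2$ in the Hermitian case.

\medskip
{\it Fourier representation.} Let $\theta_f=\pi(f-\frac12)/N$ for $1\le f\le2N$, and set
$$
 V_f=N^{-1/2}\sum_{|k|<N}a_ke^{ik\theta_f}.
$$
In the Hermitian case we add $N^{-1/2}(-1)^fa_0'$ to $V_f$, where $a_0'$ is an independent copy of $a_0$. Since $\sum_fe^{ik\theta_f}=0$ for $0<|k|<2N$, in both cases
$$
 \|u\|^2=\frac1{2N}\sum_{f=1}^{2N}|\widehat u(\theta_f)|^2,\qquad u^*Tu=\frac1{2N}\sum_{f=1}^{2N}V_f|\widehat u(\theta_f)|^2 .
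$$
In the Hermitian case put $M=2N$. In the real case $T$ commutes with the reflection $j\mapsto N+1-j$. We then treat the even and odd subspaces separately and put $M=N$. In each case $u\mapsto v=M^{-1/2}(\widehat u(\theta_f))_{f\le M}$ is an isometry onto a space
\begin{equation}\label{space}
 \cH=\big\{(\mu_f\,p(t_f))_{f\le M}:\ p\text{ a polynomial of degree}<n\big\}\subset\C^M,
\end{equation}
where $|n-M/2|\le1/2$, the $\mu_f$ are real and nonzero, and the $t_f$ are real and strictly monotone. In the Hermitian case $t=\cot(\theta/2)$ and $\mu=\sin^{N-1}(\theta/2)$. In the real case $t=\cos\theta$, and $\mu$ is $1$ or $\sin\theta$ for odd $N$, and $\cos(\theta/2)$ or $\sin(\theta/2)$ for even $N$.

The orthogonal projection $P$ onto $\cH$ is a real matrix, and $T$ becomes $H=PVP$ acting on $\cH$. We have
\begin{equation}\label{Pdiag}
 P(f,f)=\frac12\quad\text{(Hermitian case)},\qquad P(f,f)=\frac12\pm\frac{\sin N\theta_f}{2N\sin\theta_f}\quad\text{(real case)}.
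\end{equation}

Let $\phi_f$ be the contribution of the $\xi_k$ to $V_f$. By the orthogonality of the discrete Fourier and cosine transforms, the variables $V_f-\phi_f$, $f\le M$, are independent standard Gaussians, independent of $\phi$. By C1) and Parseval's identity,
\begin{equation}\label{subg}
 \P\{x^TV\ge y\}\le e^{-cy^2}\qquad(x\in\R^{2N},\ \|x\|=1,\ y>0),
\end{equation}
and the same holds for $\phi$. A union bound over a $\frac12$-net of the unit sphere of $\R^I$ shows that w.o.p.
\begin{equation}\label{size}
 \max_f\big(|V_f|+|\phi_f|\big)\le\log N,\qquad \|V\|_I^2+\|\phi\|_I^2\le C|I|
\end{equation}
for all arcs $I\subset\Z/2N\Z$ with $|I|\ge(\log N)^2$.

On this event only $|E|\le2\log N$ needs attention. The denominator in \eqref{var} changes by at most a factor $3$ when $E$ moves by $1/N$, so by a union bound we may fix $E$. Moreover $q^*u=M^{-1/2}\psi^Tv$ for a deterministic $\psi$ with $\|\psi\|_\infty\le1$. We call any such $\psi$ a {\it test sequence}. It remains to prove that for every $\e>0$, uniformly in $E$ and $\psi$, w.o.p.
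\begin{equation}\label{goal}
 |\psi^Tv|^2\le N^{\e}\big(\|v\|^2+N^2\|(H-E)v\|^2\big)\qquad\text{for all }v\in\cH .
\end{equation}
We may assume that $\e$ is small. Set
$$
 \e_0=\frac\e4,\quad n_0=\Big\lceil\log_{3/2}\frac1{\e_0}\Big\rceil+1,\quad \kappa=\frac{\e_0}{20n_0},\quad c_0=\frac\kappa{300},\quad \nu=\frac\kappa8,\quad \delta=\frac{\kappa\nu}4,\quad R=N^\delta .
$$
Large energies are covered by the following lemma, proved in Section \ref{sec:tail}.

\begin{lemma}\label{lm:tail}
Uniformly in $c_0\sqrt{\log N}\le|E|\le2\log N$, w.o.p. all $v\in\cH$ satisfy
$$
 \|v\|_1^2\le N^\e\big(\|v\|^2+N^2\|(H-E)v\|^2\big).
$$
\end{lemma}

From here until the end of Section \ref{sec:gap} we assume $|E|\le c_0\sqrt{\log N}$, and we condition on a sequence $\phi$ that obeys the bounds in \eqref{size}. Thus the $V_f$, $f\le M$, are independent Gaussians with means $\phi_f$ and variance one. All estimates are uniform in such $E$ and $\phi$.

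\medskip
{\it Local quantities.} An interval of integers $I\subset[1,M]$ is {\it interior} if $\dist(I,\{1,M\})\ge2|I|$. An affine change of $t$ does not alter $\cH$. The explicit form of $t$ shows that for an interior $I$, after such a change,
\begin{equation}\label{lip}
 |t_f-t_g|\asymp|f-g|\qquad\text{for all $f,g$ within distance $|I|$ of $I$}.
\end{equation}
Let $J(I)=\{f\in\Z:\dist(f,I)\le R|I|\}$, and call $I$ {\it admissible} if $J(I)$ is interior. Both properties pass to subintervals. For admissible $I$, $v\in\cH$ and $w\in\cH^\perp$ define
\begin{align*}
 \cE_I(v,w)&=\|v\|_{J(I)}^2+|I|^2\,\|(V-E)v-w\|_{J(I)}^2+N^{-10}|I|\big(\|v\|^2+\|w\|^2\big),\\
 X(I)=X(I,\psi)&=\sup_{(v,w)\ne0}\ \frac{\big|\sum_{f\in I}\psi_fv_f\big|^2}{\cE_I(v,w)} .
\end{align*}
Then $X(I)\le|I|$, and $X(I)$ depends only on the $V_f$ with $f\in J(I)$. Suppose that $I$ is split into intervals $I_i$ whose lengths agree within a factor $3$. Each point lies in at most $CR$ of the sets $J(I_i)$, so $\sum_i\cE_{I_i}\le CR\,\cE_I$. The Schwarz inequality gives
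\begin{equation}\label{subadd}
 X(I)\le CR\sum_iX(I_i).
\end{equation}
The next lemma compares a scale with roughly its square root. Its proof is in Section \ref{sec:step}.

\begin{lemma}\label{lm:step}
Let $I$ be admissible with $|I|\ge N^{10\kappa}$, and let $B\ge1$. Suppose that $\P\{X(I',\psi')>B\}\le N^{-10}$ for all test sequences $\psi'$ and all intervals $I'\subset I$ with $|I'|\le|J(I)|^{1/2}$. Then for every test sequence $\psi$,
$$
 \P\{X(I,\psi)>N^{5\kappa}B\}\le N^{-\kappa/4}.
$$
\end{lemma}

{\it Induction on the scale.} For $0\le\alpha\le1$ let $\beta(\alpha)$ be the infimum of those $\beta\ge0$ for which $X(I,\psi)\le N^\beta$ holds w.o.p., uniformly in $\psi$ and in admissible $I$ with $|I|\le N^\alpha$. The function $\beta$ is nondecreasing and $\beta(\alpha)\le\alpha$. We claim that
\begin{equation}\label{rec}
 \beta(\alpha)\le\max\big\{\beta(\alpha-\nu)+2\delta,\ \beta(2\alpha/3)+6\kappa\big\}\qquad(\e_0\le\alpha\le1).
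\end{equation}
Fix $\beta_1>\beta(\alpha-\nu)$ and $\beta_2>\beta(2\alpha/3)$, and let $N^{\alpha-\nu}<|I|\le N^\alpha$. Split $I$ into $\lceil2N^\nu\rceil$ nearly equal intervals $I_i$. They satisfy $N^{10\kappa}\le|I_i|\le N^{\alpha-\nu}$ and $|J(I_i)|^{1/2}\le N^{2\alpha/3}$. Call $I_i$ bad if $X(I_i)>N^{5\kappa+\beta_2}$. By Lemma \ref{lm:step} this has probability at most $N^{-2\nu}$.

Divide the $I_i$ into at most $CR$ classes so that the sets $J(I_i)$ within a class are disjoint. By independence, a class contains $m$ or more bad intervals with probability at most $(3N^{-\nu})^m$. Taking $m=\lceil\log N\rceil$, we find that w.o.p. at most $CR\log N$ intervals are bad. Also $X(I_i)\le N^{\beta_1}$ for all $i$, w.o.p. Hence \eqref{subadd} gives
$$
 X(I)\le CR\big(N^{\nu+5\kappa+\beta_2}+RN^{\beta_1}\log N\big)\qquad\text{w.o.p.},
$$
which proves \eqref{rec}.

Apply \eqref{rec} repeatedly to its first term until the argument drops below $\e_0$. This takes at most $1/\nu+1$ steps and yields
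$$
 \beta(\alpha)\le\max\{\e_0,\beta(2\alpha/3)\}+7\kappa .
$$
Iterating this inequality at most $n_0$ times, we obtain $\beta(1)\le\e_0+7\kappa n_0<2\e_0$.

An interval at distance $x$ from $\{1,M\}$ is admissible if its length is at most $x/(10R)$. So $[1,M]$ is a disjoint union of at most $CR\log N$ admissible intervals and single points. Given $v\in\cH$, choose $w=(1-P)(V-E)v$. Then $(V-E)v-w=(H-E)v$, and on the event \eqref{size},
$$
 \cE_I(v,w)\le2\big(\|v\|^2+N^2\|(H-E)v\|^2\big)
$$
for every admissible $I$. Summing over the pieces gives \eqref{goal} with the constant $C(R\log N)^2N^{2\e_0}\le N^\e$. \qed

\section{Proof of Lemma \ref{lm:step}}\label{sec:step}

Let $W$ be a diagonal matrix with $\Gamma:=-\im W>0$. Let $K=K_W$ be the inverse of $PWP$ on $\cH$, extended by zero on $\cH^\perp$. For $z=E+i\eta$ we write $K(z)=K_{V-z}$. Then $K^T=K$, $KWP=P$, and
\begin{equation}\label{ward}
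 K_W-K_{W'}=K_W(W'-W)K_{W'},\qquad \im K=K^*\Gamma K,\qquad \|\Gamma^{1/2}K\Gamma^{1/2}\|\le1 .
\end{equation}

The commutator $[t,K]$ has rank at most two. Indeed, let $v=K\sigma$ and $w=Wv-\sigma\in\cH^\perp$. Impose two linear conditions on $\sigma$: the polynomial representing $v$ in \eqref{space} has degree less than $n-1$, and $w\perp\mu t^n$. Then $tv\in\cH$ and $tw\in\cH^\perp$, so $Kt\sigma=tv=tK\sigma$. Since $[t,K]$ is also antisymmetric, there are vectors $s_f\in\C^2$ such that
\begin{equation}\label{CD}
 (t_f-t_g)K(f,g)=s_f\wedge s_g,\qquad\text{where }x\wedge y=x_1y_2-x_2y_1 .
\end{equation}
We are free to apply a common element of $SL_2(\C)$ to the $s_f$. Expanding $(t_f-t_g)^{-1}$ gives, for $f\neq g$, $t_g\ne0$ and any $d\ge1$,
\begin{equation}\label{far}
 K(f,g)=-\sum_{j<d}\frac{t_f^j}{t_g^{j+1}}\,s_f\wedge s_g+\Big(\frac{t_f}{t_g}\Big)^dK(f,g).
\end{equation}

We defer the proof of the following estimate to Section \ref{sec:span}.

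\begin{lemma}\label{lm:span}
Let $A$ be an interior interval, let $N^{-1}\le\eta\le1$ with $\eta|A|\asymp N^{\kappa/25}$, and let $K=K(E+i\eta)$. With probability at least $1-N^{-\kappa/3}$,
\begin{equation}\label{span}
 \sum_{f,g\in A}|f-g|^2|K(f,g)|^2\ge cN^{-\kappa}|A|^2\eta^{-2}.
\end{equation}
\end{lemma}

Now put $\ell=|I|$, $J=J(I)$ and
$$
 k=\lceil N^\kappa\rceil,\qquad \eta=N^{\kappa/25}k/\ell,\qquad K=K(E+i\eta),\qquad d=\lceil20/\delta\rceil .
$$
Note that $d$ does not depend on $N$. By \eqref{lip} we can normalize $t$ so that it vanishes at a point of $I$ and $|t_f-t_g|\asymp|f-g|/\ell$ on $J$. Then $|t|\le C$ on $I$ and, by monotonicity, $|t|\ge cR$ outside $J$. We may assume that $\psi$ vanishes outside $I$. Define
$$
 \Phi=\eta\sum_{j=0}^d\|Kt^j\psi\|^2 .
$$
We will show that
\begin{equation}\label{two}
 \E\,\Phi\le CRB\ell,\qquad \P\big\{X(I)>CN^{3\kappa}\eta\Phi+C\big\}\le CN^{-\kappa/3}.
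\end{equation}
Since $N^{3\kappa}\eta R\ell\le N^{9\kappa/2}$, the lemma then follows from Markov's inequality.

\medskip
{\it The expectation of $\Phi$.} Each $t^j\psi$ is a bounded multiple of a test sequence. By \eqref{ward}, it is enough to bound $\E\im\psi^*K\psi$. Let $L=|J|^{1/2}$, and note that $\eta\le1/L$. Write $V=V^\perp+\gamma\one_J/L$, where $\gamma$ is a standard Gaussian independent of $V^\perp$. For fixed $V^\perp$, the quantity $F(\gamma)=\im\psi^*K\psi$ extends to a bounded nonnegative harmonic function on $\im\gamma\le0$. The Gaussian density is at most a constant times its convolution with the standard Cauchy density. Hence $\E F(\gamma)\le C\,\E F(\gamma-i)$, that is,
\begin{equation}\label{dom}
 \E\im\psi^*K\psi\le C\,\E\im\psi^*K_1\psi,\qquad K_1=K_{V-E-i\Gamma},\quad \Gamma=\eta+\one_J/L .
\end{equation}
By \eqref{ward} and the symmetry of $K_1$,
$$
 \im\psi^*K_1\psi=\sup\big\{|\psi^Tv|^2:\ v=K_1\Gamma^{1/2}\sigma,\ \|\sigma\|=1\big\}.
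$$
For such $v$ take $w=(V-E-i\Gamma)v-\Gamma^{1/2}\sigma\in\cH^\perp$. Since $\|\Gamma^{1/2}v\|\le1$ and $1/L\le\Gamma\le2/L$ on $J$,
$$
 \|v\|_J^2\le L,\qquad \|(V-E)v-w\|_J^2\le C/L .
$$
If $\|V\|_\infty\le N$, then also $\|v\|^2+\|w\|^2\le CN^3$. Split $I$ into intervals $I_i$ with lengths in $[L/3,L]$. The preceding bounds give $\sum_i\cE_{I_i}(v,w)\le CRL$. Outside an event of probability $CN^{-9}$ we have $\|V\|_\infty\le N$ and $X(I_i)\le B$ for all $i$, and then
$$
 |\psi^Tv|^2\le\sum_iX(I_i)\sum_i\cE_{I_i}(v,w)\le C\frac{\ell B}{L}\,RL .
$$
On the exceptional event we use $\im\psi^*K_1\psi\le\ell/\eta\le N^2$. With \eqref{dom}, this proves the first bound in \eqref{two}.

\medskip
{\it A lower bound on the mass of $s\wedge h$.} For $A\subset I$ let $Q_A=\sum_{f\in A}s_fs_f^*$. By the Cauchy--Binet formula and \eqref{CD},
$$
 \det Q_A=\sum_{f<g\in A}|s_f\wedge s_g|^2=\tfrac12\big\|\one_A[t,K]\one_A\big\|_{HS}^2 .
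$$
The matrix $\one_I[t,K]\one_I$ has rank at most two and norm at most $C/\eta$. Therefore
$$
 \Delta:=(\det Q_I)^{1/2}\le C/\eta .
$$
Split $I$ into $k$ nearly equal blocks $A$. By Lemma \ref{lm:span} and Markov's inequality, with probability at least $1-CN^{-\kappa/3}$ we have $\|V\|_\infty\le N$ and at least $3k/4$ blocks satisfy
\begin{equation}\label{detA}
 \det Q_A\ge cN^{-\kappa}(k\eta)^{-2}.
\end{equation}
We work on this event. Then $Q_I$ is invertible, and after replacing $s_f$ by $\Delta^{1/2}Q_I^{-1/2}s_f$ we have $Q_I=\Delta\cdot{\rm Id}$. At most $k/4$ blocks have $\tr Q_A>8\Delta/k$. So at least $k/2$ blocks satisfy both \eqref{detA} and $\tr Q_A\le8\Delta/k$. Call them good. For a good block these two inequalities imply
\begin{equation}\label{lmin}
 \Delta\ge cN^{-\kappa/2}/\eta,\qquad \lambda_{\min}(Q_A)\ge\frac{\det Q_A}{\tr Q_A}\ge cN^{-\kappa}\Delta/k .
\end{equation}

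Let $h(t)=\sum_{j<d}h_jt^j$ with $h_j\in\C^2$, and set $|h|=\max_j\|h_j\|$. Choose $d$ good blocks and a point $f_A$ in each, so that the numbers $t_{f_A}$ are at mutual distance at least $c$. By Lagrange interpolation, $\|h(t_{f_A})\|\ge c|h|$ for one of these blocks. On that block $h$ varies by at most $C|h|/k$. Hence the sequence $(s\wedge h)_f=s_f\wedge h(t_f)$ satisfies
$$
 \|s\wedge h\|_A\ge(\Delta/k)^{1/2}\big(cN^{-\kappa/2}-C/k\big)|h|.
$$
Since $k=\lceil N^\kappa\rceil$, we obtain
\begin{equation}\label{mass}
 \Delta|h|^2\le CN^{2\kappa}\|s\wedge h\|_I^2 .
\end{equation}

Next define $\sigma^{(j)}_g=\one_I(g)\,s_g^*h_j/\Delta$. Then $\|\sigma^{(j)}\|^2=\|h_j\|^2/\Delta$ and $\sum_g\sigma^{(j)}_gs_g=h_j$. By \eqref{CD}, $s\wedge h_j=[t,K]\sigma^{(j)}$. Consequently
$$
 \psi^T(s\wedge h)=\sum_{j<d}\Big[(Kt^{j+1}\psi)^T\sigma^{(j)}-(Kt^j\psi)^T\,t\sigma^{(j)}\Big].
$$
Using \eqref{mass} and \eqref{lmin}, we get for every such $h$
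\begin{equation}\label{hom}
 |\psi^T(s\wedge h)|^2\le C\,\frac\Phi\eta\,\frac{|h|^2}\Delta\le CN^{3\kappa}\eta\,\Phi\,\|s\wedge h\|_I^2 .
\end{equation}

{\it The bound on $X(I)$.} Let $v\in\cH$, $w\in\cH^\perp$, and write $\cE=\cE_I(v,w)$. With $r=(V-E-i\eta)v-w$ we have
$$
 v=Kr=v'+v'',\qquad v'=K\one_Jr,\quad v''=K\one_{J^c}r .
$$
Since $\eta\ge1/\ell$, we have $\|r\|_J^2\le C\eta^2\cE$. Thus $\|v'\|^2\le C\cE$ and
$$
 |\psi^Tv'|^2\le\|K\psi\|^2\|r\|_J^2\le C\eta\Phi\cE .
$$
The last term of $\cE$ ensures that $\|r\|_1\le CN^7\cE^{1/2}$. By \eqref{far}, there is a polynomial $h$ of degree less than $d$ such that
$$
 |v''_f-s_f\wedge h(t_f)|\le\eta^{-1}(C/R)^d\|r\|_1\le N^{-10}\cE^{1/2}\qquad(f\in I).
$$
In particular $\|s\wedge h\|_I\le\|v\|_I+\|v'\|+\cE^{1/2}\le C\cE^{1/2}$. By \eqref{hom},
$$
 |\psi^Tv|^2\le(CN^{3\kappa}\eta\Phi+C)\,\cE .
$$
This is the second bound in \eqref{two}. \qed

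\section{Proof of Lemma \ref{lm:span}}\label{sec:span}

We begin with three facts on the dependence of $K$ on $V$. By \eqref{ward}, adding a real number $y$ to $V_f$ replaces $K$ by
\begin{equation}\label{rank1}
 K-\frac{y}{1+yK(f,f)}\,Ke_fe_f^TK,\qquad\text{where}\quad\Big|\frac{y}{1+yK(f,f)}\Big|\le\frac1{\im K(f,f)} .
\end{equation}

First, almost surely no entry $K(g,g')$ vanishes. Indeed, $K_W(g,g')$ is a rational function of $W\in\C^M$, so it suffices to see that it is not identically zero. Take $W$ supported on a set of $n$ indices other than $g,g'$. Then $K_W=\sum_fL_fL_f^T/W_f$, where $(L_f)$ is the Lagrange basis of $\cH$ for that set, and $L_f(g)L_f(g')\neq0$.

Second, $K(g,g')$ is a ratio of two affine functions of $V_f$. Hence
$$
 \zeta_f(g,g'):=\Big|\frac{K(g,f)K(f,g')}{K(g,g')}\Big|=\Big|\frac{\partial}{\partial V_f}\log K(g,g')\Big|
$$
is bounded by a sum of at most two terms $|V_f-x|^{-1}$, with $x\in\C$ independent of $V_f$. It follows that
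\begin{equation}\label{weak}
 \P\{\zeta_f(g,g')>y\}\le C/y\qquad(y>0).
\end{equation}

Third, we use Minami's lemma \cite{M} (see also \cite{GV}). It states that if $\Sigma$ is a $2\times2$ matrix with $\im\Sigma>0$, then
$$
 \int_{\R^2}\det\im\big(\diag(x_1,x_2)-\Sigma\big)^{-1}\,{\rm d}x_1{\rm d}x_2\le\pi^2 .
$$
For $g\neq g'$, the restriction $K_{\{g,g'\}}$ of $K$ to these two indices has positive definite imaginary part. By \eqref{ward} it equals $(\diag(V_g,V_{g'})-\Sigma)^{-1}$, where $\im\Sigma>0$ and $\Sigma$ is independent of $V_g,V_{g'}$. Therefore
\begin{equation}\label{minami}
 \E\big[\det\im K_{\{g,g'\}}\ \big|\ V_f,\ f\ne g,g'\big]\le C .
\end{equation}

We also need the following lemma, proved in the next section.

\begin{lemma}\label{lm:gap}
Under the assumptions of Lemma \ref{lm:span}, w.o.p.
$$
 \sum_{f,g\in A,\ f\ne g}|K(f,g)|^2\ge\eta^{-2}.
$$
\end{lemma}

Our task is to show that this mass is not confined to a neighborhood of the diagonal. Put $\ell=|A|$ and cut $A$ into five nearly equal consecutive intervals. Let $A_1$ be the first, let $A_2$ be the third, and fix a point $g_3$ in the fifth. For $g_1\in A_1$ and $g_2\in A_2$ set
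$$
 m(g_i)=\sum_{f\in A_i\setminus\{g_i\}}|K(f,g_i)|^2,\qquad \varrho=\varrho(g_1,g_2)=\frac{\ell^2|K(g_1,g_2)|^2}{m(g_1)m(g_2)} .
$$

{\it The ratio $\varrho$ is rarely small.} Any four vectors in $\C^2$ satisfy the Pl\"ucker relation
$$
 (s_f\wedge s_{g_1})(s_{g_2}\wedge s_{g_3})=(s_f\wedge s_{g_2})(s_{g_1}\wedge s_{g_3})-(s_f\wedge s_{g_3})(s_{g_1}\wedge s_{g_2}).
$$
Let $f\in A_1\setminus\{g_1\}$. All distances among the four points, except possibly $|f-g_1|$, are of order $\ell$. So \eqref{CD} and \eqref{lip} give
$$
 |K(f,g_1)K(g_2,g_3)|\le\frac{C\ell}{|f-g_1|}\Big(|K(f,g_2)K(g_1,g_3)|+|K(f,g_3)K(g_1,g_2)|\Big).
$$
Multiply by $|K(g_1,f)|$ and sum over $f$. We find
$$
 m(g_1)|K(g_2,g_3)|\le C\ell\,|K(g_1,g_2)K(g_1,g_3)|\,Z_1,\qquad Z_1=\sum_{f\in A_1\setminus\{g_1\}}\frac{\zeta_f(g_1,g_2)+\zeta_f(g_1,g_3)}{|f-g_1|}.
$$
The same holds with the indices $1$ and $2$ exchanged. In the product of the two inequalities the entries involving $g_3$ cancel, and we are left with
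$$
 \varrho\ge\frac c{Z_1Z_2}.
$$
Let $1\le y\le N$. By \eqref{weak}, some summand of $Z_i$ exceeds $y$ with probability at most $Cy^{-1}\log N$. The sum of the summands truncated at $y$ has expectation at most $C(\log N)^2$. Thus $\P\{Z_i>y\}\le Cy^{-1}(\log N)^2$, and
\begin{equation}\label{small}
 \P\{\varrho<b\}\le C\sqrt b\,(\log N)^2\qquad(N^{-1}\le b\le1).
\end{equation}

{\it Inserting the weights.} We need \eqref{small} with the weight $m(g_1)m(g_2)$. Suppose that $\varrho\le1/4$, and change $V_{g_2}$ to any other real value. By \eqref{rank1}, the column $Ke_{g_2}$ is multiplied by a nonzero scalar, so $|K(g_1,g_2)|^2/m(g_2)$ is unchanged. Since $\im K(g_2,g_2)=\eta\|Ke_{g_2}\|^2$, the column $Ke_{g_1}$ changes in norm by at most
$$
 \frac{|K(g_1,g_2)|}{\eta\|Ke_{g_2}\|}\le\frac{\sqrt{\varrho\,m(g_1)}}{\eta\ell}\le\frac12\sqrt{m(g_1)} .
$$
Hence $\varrho$ increases by at most a factor $4$. The same applies to a change of $V_{g_1}$. Let $\varrho^*$ be the value of $\varrho$ after both variables are replaced by independent copies. We conclude that for $b\le1/16$, the event $\varrho<b$ implies $\varrho^*<16b$.

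On that event also $|K(g_1,g_2)|^2\le b\,\eta^2m(g_1)m(g_2)$. Since $\im K(g_i,g_i)\ge\eta\,m(g_i)$, it follows that
$$
 \det\im K_{\{g_1,g_2\}}\ge\tfrac12\eta^2m(g_1)m(g_2).
$$
The variable $\varrho^*$ has the law of $\varrho$ and is independent of $V_{g_1},V_{g_2}$. So \eqref{minami} and \eqref{small} yield
$$
 \E\big[m(g_1)m(g_2)\one(\varrho<b)\big]\le C\eta^{-2}\sqrt b\,(\log N)^2 .
$$

Choose $b=(\eta\ell)^2N^{-\kappa}$. By Markov's inequality, the total weight of the pairs with $\varrho<b$ is at most $\eta^{-4}/2$, except with probability
$$
 C(\eta\ell)^3N^{-\kappa/2}(\log N)^2=o(N^{-\kappa/3}).
$$
By Lemma \ref{lm:gap}, applied to $A_1$ and $A_2$, the total weight of all pairs is at least $\eta^{-4}$ w.o.p. When both bounds hold,
$$
 \sum_{g_1\in A_1,\,g_2\in A_2}|K(g_1,g_2)|^2\ge\frac{b}{2\ell^2\eta^4}=\frac12N^{-\kappa}\eta^{-2}.
$$
As $|g_1-g_2|\ge c\ell$, this proves \eqref{span}. \qed

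\section{Proof of Lemma \ref{lm:gap}}\label{sec:gap}

Recall that $\kappa/25=12c_0$. Split $A$ into $\lceil N^{7c_0}\rceil$ nearly equal intervals $I$. Each of them has $\eta|I|\asymp N^{5c_0}$, and $\frac13\le P(f,f)\le\frac23$ on $I$ by \eqref{Pdiag}. Define
$$
 Y_I=\eta\sum_{f\in I}\im K(f,f)=\eta^2\sum_{f\in I}\|Ke_f\|^2 .
$$

{\it Coupling to the exterior.} We claim that
\begin{equation}\label{lowrank}
 \one_IK\one_{I^c}\text{ is within $N^{-10}$ in norm of a matrix of rank at most }C(\log N)^2 .
\end{equation}
Split $I$ into at most $C\log N$ intervals $I'$, each of which is a point or satisfies $|I'|\le c\dist(I',I^c)$. Translate $t$ so that it vanishes at a point of $I'$. If $c$ is small, \eqref{lip} and monotonicity give $|t_f/t_g|\le1/2$ for $f\in I'$ and $g\notin I$. The sum in \eqref{far} has rank at most $2d$, and taking $d=\lceil C\log N\rceil$ proves \eqref{lowrank}.

The same argument applies to $K_W$ with $W=-i$, which equals $iP$. Hence $[\one_I,P]$ has trace norm at most $C(\log N)^2$.

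\medskip
{\it The first moment of $Y_I$.} Let $W=V-E-i\eta$. Since $KW-P=PKW(1-P)$,
$$
 \big|\tr\one_I(KW-P)\big|=\big|\tr(1-P)[\one_I,P]KW\big|\le C(\log N)^2\|W\|/\eta .
$$
We have $\tr\one_IP\ge|I|/3$ and $\E\|W\|\le C\log N$. Therefore
\begin{equation}\label{trace}
 \sum_{f\in I}\E\,|W_fK(f,f)|\ge|I|/4 .
\end{equation}
Write $K(f,f)=(V_f-\Sigma_f)^{-1}$, where $\Sigma_f$ is independent of $V_f$. By \eqref{ward}, $\im\Sigma_f\ge\eta$. Thus the conditional expectation of $|W_fK(f,f)|$ given $\Sigma_f$ is always at most $C(\log N)^2$.

Let $\Lambda=\sqrt{c_0\log N}$. If $|\Sigma_f-\phi_f|>\Lambda$, we split the integral according to whether $|V_f-\phi_f|\le\Lambda/2$. This bounds the conditional expectation by
$$
 \frac{2(2+|E|+|\phi_f|)}\Lambda+Ce^{-\Lambda^2/10}(\log N)^2 .
$$
By \eqref{size}, the sum of these bounds over $f\in I$ is at most $(2\sqrt{c_0}+o(1))|I|\le|I|/8$. So \eqref{trace} implies
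$$
 \sum_{f\in I}\P\{|\Sigma_f-\phi_f|\le\Lambda\}\ge c|I|(\log N)^{-2}.
$$
The function $x\mapsto\im(x-\Sigma_f)^{-1}$ has integral $\pi/2$ over $|x-{\rm Re}\,\Sigma_f|\le\im\Sigma_f$. If $|\Sigma_f-\phi_f|\le\Lambda$, the density of $V_f$ on this interval is at least $ce^{-2\Lambda^2}=cN^{-2c_0}$. We conclude that
\begin{equation}\label{first}
 \E\,Y_I\ge N^{-3c_0}\eta|I| .
\end{equation}

{\it The second moment and independence.} By \eqref{minami} and $0\le\im K\le1/\eta$,
$$
 \E\,Y_I^2=\eta^2\sum_{f\ne g\in I}\E\det\im K_{\{f,g\}}+\eta^2\,\E\|\one_I(\im K)\one_I\|_{HS}^2\le C(\eta|I|)^2+\E\,Y_I .
$$
Together with \eqref{first}, the Paley--Zygmund inequality gives
$$
 \P\{Y_I\ge N^{c_0}\}\ge cN^{-6c_0}.
$$

For each $I$, replace $V$ outside $I$ by a fresh independent copy. Denote the resulting objects by $V'$, $K'$ and $Y_I'$. The $Y'_I$ are independent, and $Y_I'$ has the law of $Y_I$. So, except with probability $\exp(-cN^{c_0})$, some $I$ has $Y_I'\ge N^{c_0}$. The matrix
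$$
 \one_I(K-K')\one_I=\one_IK\one_{I^c}(V'-V)K'\one_I
$$
has norm at most $2/\eta$. By \eqref{lowrank}, w.o.p. all but $C(\log N)^2$ of its singular values are below $N^{-5}$. Thus $|Y_I-Y_I'|\le C(\log N)^2$, and w.o.p. some $I$ has $Y_I\ge N^{c_0}/2$.

Finally, $|K(f,f)|^2\le P(f,f)\|Ke_f\|^2\le\frac23\|Ke_f\|^2$ for $f\in I$, and \eqref{lowrank} gives $\eta^2\|\one_{I^c}K\one_I\|_{HS}^2\le C(\log N)^2$. For the interval just found,
$$
 \eta^2\sum_{f\ne g\in I}|K(f,g)|^2\ge\tfrac13Y_I-C(\log N)^2\ge1 .
$$
\qed

\section{Proof of Lemma \ref{lm:tail}}\label{sec:tail}

In this section $\phi$ is random again, and distances are measured on the cycle $\Z/M\Z$ or $\Z/2N\Z$. Define
$$
 U_f=\frac{V_f}E\,\one\big(|V_f|\le|E|/2\big)\quad(f\le2N),\qquad S=\{f\le M:|V_f|>|E|/2\}.
$$
Apply \eqref{subg} to all choices of signs. This shows that $m$ given indices all lie in $S$ with probability at most $2^me^{-cmE^2}\le(2N^{-2\chi})^m$, where $\chi\in(0,1/2)$ depends on $c_0$. Taking $m=\lceil\log N\rceil$ and using \eqref{size}, we see that w.o.p.
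\begin{equation}\label{sparse}
 |S\cap I|\le\log N\ \ \text{if }|I|\le N^\chi,\qquad \|U\|_I^2\le C|I|/E^2\ \ \text{if }|I|\ge(\log N)^2 .
\end{equation}
Here $I$ ranges over the arcs of $\Z/M\Z$ and of $\Z/2N\Z$, respectively. We condition on $\phi$, $S$ and $U$, and we assume \eqref{sparse} and $\|\phi\|_\infty\le\log N$. Put $\nu_1=\min\{\chi/3,\e/4\}$.

\medskip
{\it The nonresonant part.} Let $K_0=(1-PU)^{-1}P$, the inverse of $P(1-U)P$ on $\cH$. It is real symmetric and $\|K_0\|\le2$. We claim that
\begin{equation}\label{kernel}
 |K_0(f,g)|\le N^{\nu_1}/\dist(f,g)\qquad(f\ne g).
\end{equation}
The proof is a Neumann series in a weighted space. Similar series are used in \cite{DR} to bound orthogonal polynomials.

Let $P^\circ$ be the projection in $\C^{2N}$ onto all sequences $(\widehat u(\theta_f))_{f\le2N}$, and let $K^\circ=(1-P^\circ U)^{-1}P^\circ$. In the Hermitian case $K_0=K^\circ$. In the real case
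$$
 K_0(f,g)=K^\circ(f,g)\pm K^\circ(f,2N+1-g),
$$
and the reflected point is at distance at least $|f-g|$ from $f$. So it suffices to estimate $K^\circ$.

The Dirichlet kernel obeys $|P^\circ(f,g)|\le C/\dist(f,g)$. Fix $f_0$, and set
$$
 a=\frac12-\frac{\nu_1}4,\qquad \rho_f=(\log N)^2+\dist(f,f_0),\qquad \omega_f=\rho_f^{-a}.
$$
Considering separately whether $\rho_f$ and $\rho_g$ agree within a factor $2$, we find
$$
 \big|(\omega P^\circ\omega^{-1}-P^\circ)(f,g)\big|\le C\,\frac{1+\omega_f/\omega_g}{\rho_f+\rho_g}.
$$
Decompose $(\omega P^\circ\omega^{-1}-P^\circ)U$ into the blocks $2^j\le\rho_f<2^{j+1}$, $2^k\le\rho_g<2^{k+1}$. By \eqref{sparse}, such a block has Hilbert--Schmidt norm at most $C|E|^{-1}2^{-(1/2-a)|j-k|}$. Hence
$$
 \|\omega P^\circ U\omega^{-1}\|\le\frac12+\frac C{|E|}\le\frac34 .
$$
It follows that $\|\omega(1-P^\circ U)^{-1}x\|\le4\|\omega x\|\le CN^{\nu_1/4}\|x\|_\infty$ for every $x$. Reading off the coordinate $f_0$, which is arbitrary, we get
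$$
 \|(1-P^\circ U)^{-1}x\|_\infty\le CN^{\nu_1/4}(\log N)\|x\|_\infty .
$$
The commutator of $e^{i\theta}$ with $P^\circ$ telescopes to $x_1y_1^*-x_2y_2^*$, where the entries of $x_i,y_i$ have modulus $(2N)^{-1/2}$. Moreover
$$
 [e^{i\theta},K^\circ]=(1-P^\circ U)^{-1}[e^{i\theta},P^\circ](1-UP^\circ)^{-1}.
$$
Therefore $|K^\circ(f,g)|\dist(f,g)\le CN^{\nu_1/2}(\log N)^2$, which proves \eqref{kernel}.

\medskip
{\it The resonant part.} Consider the real symmetric matrix
$$
 D=\diag(E/V_f)_{f\in S}-\one_SK_0\one_S
$$
on $\C^S$, and let $D_I$ be its restriction to $S\cap I$. We have $\|D\|\le4$. Under our conditioning the variables $E/V_f$, $f\in S$, are independent. Their densities are at most $C(\log N)^3$, by the Gaussian tail bound $\int_x^\infty e^{-y^2/2}{\rm d}y\ge ce^{-x^2/2}/(1+x)$ for $x\geq 0$.

We use the eigenvalue counting estimate of \cite{CGK} (see also \cite{GV}). Suppose that independent variables with densities at most $p$ are added to the diagonal of a fixed $m\times m$ Hermitian matrix. Then a real interval $\mathcal J$ contains at least $k$ eigenvalues with probability at most $(Cpm|\mathcal J|)^k/k!$. A union bound over intervals with endpoints in $N^{-2}\Z\cap[-5,5]$ shows that w.o.p.
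\begin{equation}\label{count}
 \#\{\text{eigenvalues in }\mathcal J\}\le(\log N)^4(1+m|\mathcal J|)\qquad\text{for all }\mathcal J .
\end{equation}
This holds simultaneously for $D$ and for the polynomially many matrices $D'$ defined below, with $m$ the size of the matrix. We work on this event.

Let $\ell_k=MN^{-k\nu_1}$. We show by descending induction on $k$ that all unit eigenvectors of $D_I$ have $\ell^1$-norm at most $B_k=(\log N)^{C_k}$. Here $I$ is any arc of length at most $\ell_k$ if $k\ge1$, and the whole cycle if $k=0$. For the first $k$ with $\ell_k\le N^\chi$ this follows from \eqref{sparse}. The number of steps is bounded.

Suppose that $\ell_k>N^\chi$ and that the claim holds for $k+1$. Let $D_I\sigma=\lambda\sigma$ with $\|\sigma\|=1$. Partition the cycle into arcs with lengths in $[\ell_{k+1}/3,\ell_{k+1}]$, and let $d(g)$ be the distance from $g$ to the complement of its arc. The average of $1/d(g)$ over the $M$ rotations of the partition is at most $C\ell_{k+1}^{-1}\log N$. So some rotation satisfies
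$$
 \sum_g\frac{|\sigma_g|}{d(g)}\le\frac{C\log N}{\ell_{k+1}}\|\sigma\|_1 .
$$
For this rotation, let $D'$ be obtained from $D_I$ by deleting the entries that join different arcs. By \eqref{kernel}, the vector $y=(D'-\lambda)\sigma$ obeys
$$
 \|y\|_\infty\le CN^{2\nu_1}\ell_k^{-1}(\log N)\|\sigma\|_1 .
$$
By the induction hypothesis, $D'$ has an orthonormal eigenbasis $\varphi_\alpha$, with eigenvalues $\lambda_\alpha$, such that $\|\varphi_\alpha\|_1\le B_{k+1}$. Thus
$$
 |\varphi_\alpha^*\sigma|\le\min\Big\{1,\ \frac{B_{k+1}\|y\|_\infty}{|\lambda_\alpha-\lambda|}\Big\}.
$$
By \eqref{sparse}, the size of $D'$ is at most $\bar m=C\ell_kN^{-\chi}\log N$. Use the first bound when $|\lambda_\alpha-\lambda|\le1/\bar m$ and the second otherwise. Summing dyadically with \eqref{count}, we obtain
$$
 \|\sigma\|_1\le B_{k+1}\sum_\alpha|\varphi_\alpha^*\sigma|\le C(\log N)^4B_{k+1}+C(\log N)^7B_{k+1}^2N^{2\nu_1-\chi}\|\sigma\|_1 .
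$$
The last coefficient tends to zero, and the induction is complete.

Now expand an arbitrary $\sigma\in\C^S$ in an eigenbasis of $D$. By \eqref{count}, the eigenvalues of $D$ satisfy $\sum_\alpha(1+N^2\lambda_\alpha^2)^{-1}\le C(\log N)^4$. The Schwarz inequality gives
\begin{equation}\label{l1}
 \|\sigma\|_1\le(\log N)^C\big(\|\sigma\|+N\|D\sigma\|\big).
\end{equation}

{\it Conclusion.} Let $v\in\cH$, $r=(H-E)v$ and $\sigma=\one_SVv/E$. Then $P(1-U)v=P\sigma-r/E$, and so
$$
 v=K_0(\sigma-r/E),\qquad D\sigma=-\one_SK_0r/E .
$$
On the event \eqref{size} we have $\|\sigma\|\le(\log N)\|v\|$, and always $\|D\sigma\|\le2\|r\|$. By \eqref{kernel} and \eqref{l1},
$$
 \|v\|_1\le CN^{\nu_1}(\log N)\|\sigma\|_1+2\sqrt M\|r\|\le N^{\nu_1}(\log N)^C\big(\|v\|+N\|r\|\big).
$$
Since $\nu_1\le\e/4$, the lemma follows. \qed

\section{Delocalization of eigenvectors}

It remains to deduce Theorem \ref{thm:deloc}. Apply Theorem \ref{thm:green} to each of the $N$ coordinate vectors, with $2\e$ and $D+1$ in place of $\e$ and $D$. With probability at least $1-N^{-D}$ we have $\im G_{jj}(E+i/N)\le N^{2\e}$ for all $j$ and all real $E$. If $Tu=\lambda u$ and $\|u\|=1$, then \eqref{var} with $E=\lambda$ gives
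$$
 |u_j|^2\le\frac1N\im G_{jj}(\lambda+i/N)\le N^{-1+2\e}\qquad(1\le j\le N).
$$
\qed

\end{document}
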